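\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
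\newcommand{\Cp}{{\CC_p}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\OCp}{\sO_{\CC_p}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\Sb}{{\overline{\Sigma}}}
\newcommand{\one}{\underline{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\regsum}{\sideset{}{^*}\sum}

\title[$p$-adic Hecke $L$-functions and their families]
{$p$-adic Hecke $L$-functions of totally imaginary fields and the families on which they exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

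\begin{document}

\begin{abstract}
We construct $p$-adic $L$-functions for Hecke characters of totally imaginary fields, for every prime $p$ and through every critical infinity type. We also determine the linear families of characters on which these functions exist: they are the families on which a certain slope is constant. For a non-ordinary CM type, no choice of periods, Euler factors and Gauss sums gives a $p$-adic $L$-function on the family of all infinity types. The main ingredient is the expansion of an Eisenstein--Kronecker class at the torsion points of an abelian variety and its dual.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Since Kubota and Leopoldt, a $p$-adic $L$-function is an analytic function on a space of $p$-adic characters whose values at algebraic points are critical $L$-values, up to periods and local factors. For Hecke characters of totally real fields such functions are due to Barsky, Cassou-Nogu\`es and Deligne--Ribet. The other fields with critical Hecke characters are the totally imaginary fields $L$ containing a CM field. There a critical character singles out a CM type $\Sigma$, and its infinity type is $\beta-\alpha$ with $\alpha\in\NN_{>0}^\Sigma$ and $\beta\in\NN^{\Sb}$.

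What is known depends on the position of $\Sigma$ at $p$. For $\frp\mid p$ let $\Sigma_\frp\subset\Sigma$ and $\Sb_\frp\subset\Sb$ consist of the embeddings which induce $\frp$. One calls $\Sigma$ \emph{ordinary} if, for each $\frp$, one of these two sets is empty. In that case Katz \cite{Ka78} (for CM fields) and Kings--Sprang \cite{KS25} (in general) interpolate all critical values. At non-split primes of imaginary quadratic fields there are the one-variable constructions of Katz \cite{Ka77}, Boxall \cite{Box} and Schneider--Teitelbaum \cite{ST}; see \cite{BKT} for fixed $\beta\neq0$. There are also the two-variable functions of Andreatta--Iovita \cite{AI}, for a fixed large conductor at $p$. For arbitrary $L$ and $\Sigma$, Kings and Sprang \cite[Theorem A]{KS26} recently constructed a rigid analytic function interpolating the values with $\beta=0$, when $p$ is unramified in $L$ and the tame level $\frf$ is non-trivial. They expect that a fixed $\beta$ can be treated, and they leave open the families in which $\alpha$ and $\beta$ both vary.

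In this paper we treat both questions, for every $p$ and $\frf$. Let $X$ be the character variety of $\Gal(L(p^\infty\frf)/L)$. By a \emph{family} we mean the subvariety of $X$ on which the weight lies in a given affine space of infinity types, see Definition \ref{def:family}. The conductor at $p$ is not restricted. At each $\frp\mid p$ there are two standard local factors $E^\pm_\frp$, and \cite{KS26} uses $E_\frp^+$ throughout. For a choice of signs $\eps=(\eps_\frp)_{\frp\mid p}$ we define the \emph{slope} of a critical character as
\begin{equation}\label{eq:slope}
h_\eps:=\sum_{\eps_\frp=+}\ \sum_{\tau\in\Sb_\frp}(\beta(\tau)+1)+\sum_{\eps_\frp=-}\ \sum_{\sigma\in\Sigma_\frp}\alpha(\sigma).
\end{equation}

\begin{maintheorem}[see Theorem \ref{thmA}]
On every family $\cX$ of constant slope there is a unique function $L_p$, rigid analytic except for at most two simple poles, such that
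\[
\frac{L_p(\chi)}{\Omega_p^{\alpha+\beta}}=(\alpha-\one)!\,(2\pi\ii)^{|\beta|}\prod_{\frp\mid p}E_\frp^{\eps_\frp}(\chi)\,\frac{L_\frf(\chi,0)}{\Omega^{\alpha+\beta}}
\]
for all critical $\chi\in\cX$.
\end{maintheorem}

This covers every fixed $\beta$, and it contains the theorem of \cite{KS26}, see Corollary \ref{cor:beta}. It also covers non-ordinary families in several variables in which both $\alpha$ and $\beta$ move, see Example \ref{ex:families}. The condition on the slope is sharp.

\begin{maintheorem}[see Theorem \ref{thmB}]
If the slope is not constant on $\cX$, then no non-zero meromorphic function on a connected component of $\cX$ satisfies this formula. This remains true if the periods are replaced by an arbitrary function of the infinity type.
\end{maintheorem}

One would most like to have a function on the family $\cX_{\mathrm{all}}$ of all infinity types. If $\Sigma$ is ordinary, there is an $\eps$ with $h_\eps=0$, and Theorem A applies. Otherwise a change of the local factors does not help.

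\begin{maintheorem}[see Theorem \ref{thmC}]
Suppose that $\Sigma$ is not ordinary, and let $f\neq0$ be rigid analytic on a connected component of $\cX_{\mathrm{all}}$. Then $f$ does not interpolate the values $L_\frf(\chi,0)$, whichever periods, $\Gamma$-factors, Euler factors and Gauss sums are used. Nor is $f$ divisible, along every curve of fixed $\beta$, by the function of Theorem A with all signs $+$.
\end{maintheorem}

Two difficulties of this kind were known for imaginary quadratic fields. The Kronecker theta function has too small a radius of convergence for $p$-adic Fourier theory \cite{BK,BKY}. Also, the root number is not constant on the self-dual line, which leads to signed theories \cite{Ru,BKNO}. Theorem C concerns scalar functions and the two kinds of normalization just named. It does not exclude substitutes such as the signed ones.

In the first part we construct a variant of the Eisenstein--Kronecker class of \cite{KS25}, and expand it at the torsion points $(x,y)$ of $\cA\times\cA^\vee$, for a CM abelian scheme $\cA$. The key fact is that each expansion is an explicit exponential, depending on $(x,y)$, times a series which converges on a polydisc independent of $(x,y)$. The use of the Poincar\'e bundle goes back to Bannai--Kobayashi \cite{BK}, and that of equivariant coherent cohomology to \cite{KS25}. Torsion points on both factors, ramified primes and a choice of sign at each $\frp$ also occur in Liu's work \cite{Liu} on $\mathrm{GL}_n\times\mathrm{GL}_n$, $n\geq2$, where the set of infinity types is finite.

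In the second part we deduce a series for the critical values, similar to Washington's formula \cite{Wa} for the Kubota--Leopoldt function. It converges on families of constant slope. It also converges in all variables near a sufficiently ramified character, but then with a period that depends on the conductor, as in \cite{AI}. Comparing two conductors proves Theorems B and C.

\part{Expansions on the Poincar\'e bundle}

We construct integral germs of sections of the Poincar\'e bundle whose Taylor coefficients at torsion points compute zeta values, and we estimate these coefficients.

\section{The Poincar\'e bundle of a CM abelian variety}

\begin{notation}
Throughout, $L$ is totally imaginary of degree $2d$ with maximal CM subfield $K$, and $\Sigma\subset J:=\Hom(L,\overline\QQ)$ is induced from a CM type of $K$. We fix $\overline\QQ\subset\CC$, a prime $p$ and an identification of fields $\CC\cong\Cp$. Let $J_\frp=\Sigma_\frp\sqcup\Sb_\frp$ be the set of embeddings which induce $\frp$. They extend to $L_\frp$, and by projection to the finite adeles. For $a\in L_\frp$ and $\mu\in\ZZ^J$ put $a^\mu:=\prod_{\sigma\in J_\frp}\sigma(a)^{\mu(\sigma)}$, with $0^0=1$. For an adele we take the product over all $\frp\mid p$.

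We put $\one:=\sum_{\sigma\in\Sigma}\sigma$ and $\ee(u):=\exp(2\pi\ii u)$. For a multi-index $i$ we write $|i|$ for the sum of its entries, and $(a)_i:=i!\binom{a}{i}$. We fix a finite idele $\delta$ generating the different. The character $\psi(a):=\ee(\Tr(a/\delta))$ of the finite adeles, with the trace taken in $\QQ/\ZZ$, has local components $\psi_v$ of conductor $\sO_v$.
\end{notation}

Let $\Lambda$ be a fractional ideal prime to $p$ and $\Lambda^*$ its dual for the trace form. Consider
\[
A:=\CC^\Sigma/\Lambda,\qquad A^\vee:=\CC^{\Sb}/\Lambda^*,
\]
with coordinates $z=(z_\sigma)$ and $w=(w_\tau)$. We write $a\cdot z:=\sum_{\sigma\in\Sigma}\sigma(a)z_\sigma$ and $a\cdot w:=\sum_{\tau\in\Sb}\tau(a)w_\tau$. By the theory of complex multiplication and \cite{SeT}, $A$ with its $\sO_L$-action comes from an abelian scheme $\cA$ over a discrete valuation ring $R$, the intersection of a number field with $\OCp$.

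Let $\sP$ be the Poincar\'e bundle on $\cA\times\cA^\vee$, with its structure of a biextension. The Appell--Humbert description \cite[\S9]{Mu} identifies $\cA^\vee(\CC)$ with $A^\vee$, in such a way that the pull-back of $\sP$ to $\CC^\Sigma\times\CC^\Sb$ has a nowhere vanishing section $\sfs$ with
\begin{equation}\label{eq:automorphy}
\sfs(z+\lambda,w)=\ee(\lambda\cdot w)\,\sfs(z,w),\qquad \sfs(z,w+\lambda^*)=\ee(-\lambda^*\cdot z)\,\sfs(z,w)
\end{equation}
for $\lambda\in\Lambda$, $\lambda^*\in\Lambda^*$. This section is a homomorphism in each variable for the biextension laws. A unit $\gamma\in\sO_L^\times$ acts on $\cA\times\cA^\vee$ by $(\gamma,\gamma^{-1})$. The action lifts to $\sP$ and fixes $\sfs$.

\begin{definition}
For $x,y\in L$ put $\sfs_y(z):=\ee(y\cdot z)\sfs(z,y)$, $\sfs'_x(w):=\ee(-x\cdot w)\sfs(x,w)$ and
\begin{equation}\label{eq:frame}
\sfs_{x,y}(z,w):=\sfs'_x(y)\,\sfs_y(z)\,\sfs'_x(w)\,\sfs(z,w)\in\sP_{(x+z,y+w)}.
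\end{equation}
The \emph{expansion} $f_{x,y}\in\CC[[z,w]]$ of a germ $f$ of a section of $\sP$ at $(x,y)$ is defined by $f(x+z,y+w)=f_{x,y}(z,w)\,\sfs_{x,y}(z,w)$. Let $\varphi_{x,y}\colon L\to\CC$ be the function which equals $\ee(\Tr y\lambda)$ for $\lambda\in x+\Lambda$ and vanishes elsewhere.
\end{definition}

By \eqref{eq:automorphy}, replacing $(x,y)$ by $(x+\lambda,y+\lambda^*)$ multiplies both $f_{x,y}$ and $\varphi_{x,y}$ by $\ee(\Tr\lambda^*x)$. The $\varphi_{x,y}$ belonging to distinct points of $A\times A^\vee$ are linearly independent.

\section{Complex and $p$-adic periods}

In this section and the next we consider $\cA$ over $\OCp$.

\begin{lemma}\label{lem:lift}
Let $m\geq1$ and $my\in\Lambda^*$. Let $\mathcal G_y$ be the extension of $\cA$ by $\mathbb G_m$ defined by the torsion point $y$. Then $z\mapsto\sfs_y(mz)$ comes from a homomorphism $\cA\to\mathcal G_y$ over $\OCp$ which lifts $[m]$. Its value at $x\in m^{-1}\Lambda/\Lambda$ is $\ee(\Tr mxy)$. The symmetric statement holds for $\sfs'_x$, with the value $\ee(-\Tr mxy)$.
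\end{lemma}
\begin{proof}
The extension $[m]^*\mathcal G_y=\mathcal G_{my}$ splits, so $[m]$ lifts. Over $\CC$ the lift is unique, because $\Hom(A,\mathbb G_m)=0$. The map $\sfs_y$ is a homomorphism, and $\sfs_y(\lambda)=\ee(\Tr y\lambda)$ for $\lambda\in\Lambda$ by \eqref{eq:automorphy}. Hence $z\mapsto\sfs_y(mz)$ descends to $A$ and is this lift.
\end{proof}

These values are the Weil pairing. Cartier duality therefore gives isomorphisms
\begin{align*}
\Lambda^*\otimes\ZZ_p&\cong\Hom(\cA[p^\infty],\mu_{p^\infty}),&a&\mapsto q_a,&q_a(x)&=\ee(\Tr ax),\\
\Lambda\otimes\ZZ_p&\cong\Hom(\cA^\vee[p^\infty],\mu_{p^\infty}),&b&\mapsto q'_b,&q'_b(y)&=\ee(-\Tr by).
\end{align*}
On the formal groups, $\log q_a$ and $\log q'_b$ are linear forms in $z$ and in $w$. By $\sO_L$-linearity there are multiples $Z_\sigma$ of $z_\sigma$ and $W_\tau$ of $w_\tau$ with
\begin{equation}\label{eq:ZW}
q_a=\exp(-\delta a\cdot Z),\qquad q'_b=\exp(-b\cdot W).
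\end{equation}
By Tate's theorem \cite[\S4]{Ta}, the differentials of the homomorphisms from $\cA[p^\infty]$ to $\mu_{p^\infty}$ span the cotangent space over $\Cp$, and likewise for $\cA^\vee$. So all $Z_\sigma$ and $W_\tau$ are non-zero. They do not depend on $\Lambda$, since an inclusion of lattices prime to $p$ induces isomorphisms of the $p$-divisible groups which respect $z$, $w$, $q$ and $q'$.

\begin{definition}
Choose non-zero multiples $\omega_\sigma$ of $dz_\sigma$ and $\omega_\tau$ of $dw_\tau$ which are defined over $\overline\QQ$. The periods $\Omega\in(\CC^\times)^J$ and $\Omega_p\in(\CC_p^\times)^J$ are given by
\[
\omega_\sigma=\Omega(\sigma)\,dz_\sigma=-\Omega_p(\sigma)\,dZ_\sigma,\qquad \omega_\tau=\Omega(\tau)\,dw_\tau=\Omega_p(\tau)\,dW_\tau .
\]
\end{definition}

\section{Expansions at torsion points}

For $\varrho>0$ let $\mathcal R_\varrho$ be the ring of series $\sum B_{ij}Z^iW^j$ with $|B_{ij}|_p\leq\varrho^{-|i|-|j|}$. Here $i\in\NN^\Sigma$ and $j\in\NN^\Sb$.

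\begin{proposition}\label{prop:expansion}
There is a $\varrho>0$ with the following property. Let $x,y\in L$, and let $f$ lie in the stalk of $\sP$ at the reduction of the point $(x,y)$. Then
\[
f_{x,y}\in\exp(\delta y\cdot Z+x\cdot W)\,\mathcal R_\varrho .
\]
\end{proposition}
\begin{proof}
Let $\OCp[[T]]$ be the ring of the formal group $\widehat\cA\times\widehat\cA^\vee$. The translate of $f$ by $(x,y)$ is a section over this ring, and the biextension laws are defined over $\OCp$. So it suffices to compare each of the four factors in \eqref{eq:frame} with an integral generator.

By Lemma \ref{lem:lift}, $\sfs'_x(y)$ is the image of a torsion point under a homomorphism defined over $\OCp$. It is therefore an integral generator.

Choose $m$ with $my\in\Lambda^*$. By Lemma \ref{lem:lift}, the homomorphism of formal groups $z\mapsto\sfs_y(mz)\,q_{my}(z)^{-1}$ is trivial on the generic fibre of the finite flat group $\widehat\cA[m]$, hence on $\widehat\cA[m]$. It factors through the isogeny $[m]$ and gives a splitting $\widetilde\sfs$ of $\mathcal G_y$ over $\widehat\cA$, defined over $\OCp$. By \eqref{eq:ZW} we have $\sfs_y=\exp(-\delta y\cdot Z)\,\widetilde\sfs$. In the same way, $\sfs'_x$ is $\exp(-x\cdot W)$ times an integral generator.

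Finally, write $\sfs=\exp(Q)\,\mathsf g$, where $\mathsf g$ generates $\sP$ over $\OCp[[T]]$ and $Q\in\Cp[[Z,W]]$ has no constant term. Since $\sfs(pz,pw)=\sfs(z,w)^{p^2}$, the series $Q(pZ,pW)-p^2Q(Z,W)$ is the logarithm of an element of $1+(T)\OCp[[T]]$. It has a positive radius of convergence, because the exponential $T(Z,W)$ of the formal group has one. As $|p^k-p^2|_p=|p^2|_p$ for $k\geq3$, the series $Q$ has a positive radius of convergence too.

For small $\varrho$ the ring $\mathcal R_\varrho$ thus contains $\OCp[[T]]$ and $\exp(-Q)$. Neither depends on $(x,y)$.
\end{proof}

\section{The Eisenstein--Kronecker class and the element $\vartheta$}

We follow the construction of \cite[\S2]{KS25}, but work away from the origin of $\cA^\vee$. For equivariant cohomology see \cite[Appendix A]{KS25}.

Let $\Gamma\subset\sO_L^\times$ be torsion-free of finite index. It acts on
\[
\cH:=\Bigl\{r\in\RR_{>0}^\Sigma:\prod r_\sigma=1\Bigr\}
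\]
by $(\gamma r)_\sigma=|\sigma(\gamma)|^{-2}r_\sigma$. By the unit theorem $\cH/\Gamma$ is a compact torus of dimension $d-1$, and a classifying space for $\Gamma$. We order $\Sigma$ and orient $\cH$.

Over $R$, let $\cU\subset\cA$ and $\cU^\vee\subset\cA^\vee$ be the complements of the zero sections, and put $\sM:=\sP\otimes\mathrm{pr}_1^*\Omega^d_{\cA/R}$. The bundle $\sP$ is trivialized along $Y:=0\times\cU^\vee$. So there is a canonical fundamental class in $H^d_Y(\cA\times\cU^\vee,\sM)$. In any local coordinates $u_1,\dots,u_d$ at the origin of $\cA$, it is given by the \v Cech cocycle $du_1\wedge\dots\wedge du_d/(u_1\cdots u_d)$.

\begin{proposition}\label{prop:class}
There is a unique class $\Theta\in H^{d-1}(\cU\times\cU^\vee,\Gamma;\sM)$ whose residue is the fundamental class.
\end{proposition}
\begin{proof}
A non-trivial line bundle in $\mathrm{Pic}^0$ has no cohomology \cite[\S8]{Mu}. By base change, $\sM$ has no cohomology on $\cA\times\cU^\vee$, and hence no equivariant cohomology. So the residue map to $H^d_Y(\cA\times\cU^\vee,\Gamma;\sM)$ is bijective. Cohomology with support in $Y$ vanishes in degrees less than $d$. The target is therefore $H^d_Y(\cA\times\cU^\vee,\sM)^\Gamma$, which contains the fundamental class.
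\end{proof}

Let $\mathbf M:=\prod_P\sM_P$ be the product of the stalks at the closed points $P$ of the special fibre of $\cU\times\cU^\vee$. On the $\Gamma$-scheme $\coprod_P\Spec\sO_P$ the sheaf $\sM$ has no higher cohomology. So $\Theta$ pulls back to a class in $H^{d-1}(\Gamma,\mathbf M)$.

\begin{definition}
We choose $\vartheta\in\mathbf M$ representing the cap product of this class with $[\cH/\Gamma]$, which lies in the coinvariants $\mathbf M_\Gamma$.
\end{definition}

\section{$\vartheta$ and zeta values}

Call $(x,y)\in L^2$ \emph{admissible} if neither $x\in L/\Lambda$ nor $y\in L/\Lambda^*$ is killed by a power of $p$. Such a point reduces into $\cU\times\cU^\vee$. Every $f\in\mathbf M$ then has an expansion $f_{x,y}$, where we trivialize $\Omega^d$ by $dz:=\bigwedge_\sigma dz_\sigma$.

Fix $\alpha\in\NN_{>0}^\Sigma$ and $\beta\in\NN^\Sb$. For a finite sum $\Phi=\sum a_{x,y}\varphi_{x,y}$ over admissible pairs put
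\[
\ell_\Phi(f):=\sum a_{x,y}\,\bigl(\partial_z^{\alpha-\one}\partial_w^\beta f_{x,y}\bigr)(0,0).
\]
By the end of Section 1, this depends only on the function $\Phi$.

\begin{theorem}\label{thm:zeta}
Suppose that $\Phi(\gamma\lambda)=\gamma^{\alpha-\beta}\Phi(\lambda)$ for all $\gamma\in\Gamma$. Then
\[
\zeta(\Phi,s):=\sum_{\lambda\in L^\times/\Gamma}\Phi(\lambda)\lambda^{\beta-\alpha}N(\lambda)^{-s}
\]
extends to an entire function, and
\[
\ell_\Phi(\vartheta)=\pm(-1)^{|\alpha-\one|}(\alpha-\one)!\,(2\pi\ii)^{|\beta|}\,\zeta(\Phi,0).
\]
The sign does not depend on $\Phi$, $\alpha$ or $\beta$.
\end{theorem}

The proof uses summation against a non-trivial additive character, a device familiar from \cite{CN}. Let $y\notin\Lambda^*$ and $\ee_y(\lambda):=\ee(\Tr y\lambda)$. Choose $\lambda_0\in\Lambda$ with $\ee_y(\lambda_0)\neq1$, and put $\Delta g(\lambda):=g(\lambda+\lambda_0)-g(\lambda)$. Let $g$ be a function on a coset of $\Lambda$ all of whose $k$-fold differences are $O(\|\lambda\|^{m-k})$, for some $m$ and all $k$. For large $k$ define
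\[
\regsum_\lambda\ee_y(\lambda)g(\lambda):=\bigl(\ee_y(\lambda_0)^{-1}-1\bigr)^{-k}\sum_\lambda\ee_y(\lambda)\,\Delta^kg(\lambda).
\]
This is the ordinary sum if $g$ is summable. As difference operators commute, it is therefore independent of $k$ and $\lambda_0$. It is compatible with translations and with automorphisms of $\Lambda$. It commutes with differentiation in parameters, if the bounds hold locally uniformly for the derivatives. All this applies to products of polynomials with translates of smooth homogeneous functions on $\CC^\Sigma\setminus0$.

\begin{proof}
\emph{Step 1: reduction.} One has $(\gamma^*f)_{x,y}(z,w)=\gamma^{\one}f_{\gamma x,\gamma^{-1}y}(\gamma z,\gamma^{-1}w)$ and $\varphi_{\gamma x,\gamma^{-1}y}(\gamma\lambda)=\varphi_{x,y}(\lambda)$. So $\ell_\Phi$ is $\Gamma$-invariant, and $\ell_\Phi(\vartheta)$ is the value of $\ell_\Phi(\Theta)\in H^{d-1}(\Gamma,\CC)$ on $[\cH/\Gamma]$. Passing to a subgroup of finite index multiplies both sides of the formula by the index. Each $\varphi_{x,y}$ is fixed by such a subgroup. We may thus assume that $\Phi=\varphi_{x,y}$, that $\Gamma$ fixes $\Phi$, and that $\gamma^{\alpha-\beta}=1$ on $\Gamma$.

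\emph{Step 2: the analytic class.} Restrict $\sM$ to the product of $A$ with the $|\beta|$-th infinitesimal neighbourhood of $y$. This gives an equivariant holomorphic vector bundle $\mathscr F$ on $A$. In the invariant frame $\ee(y\cdot z)\sfs(z,y+w)\,dz$, its sections are the functions $g$ with values in $\CC[w]/(w)^{|\beta|+1}$ such that
\[
g(z+\lambda)=\ee_y(\lambda)^{-1}\ee(-\lambda\cdot w)\,g(z).
\]
The functional $\ell_\Phi$ factors through an infinitesimal neighbourhood of $(x,y)$. So $\ell_\Phi(\Theta)$ can be computed from the image of $\Theta$ in the analytic group $H^{d-1}(A\setminus0,\Gamma;\mathscr F)$. The bundle $\mathscr F$ is an iterated extension of a non-trivial element of $\mathrm{Pic}^0(A)$. As in Proposition \ref{prop:class}, the image of $\Theta$ is therefore determined by its non-equivariant residue.

The analytic group is computed by the $\Gamma$-invariant smooth $\mathscr F$-valued forms in $d\bar z$ and $dr$ on $(A\setminus0)\times\cH$, with the differential $D=\bar\partial+d_r$. Indeed, these forms give a fine resolution of the inverse image of $\mathscr F$, and $\Gamma$ acts freely and properly on the contractible space $\cH$.

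\emph{Step 3: a representative.} Choose a smooth partition of unity $\rho_1,\dots,\rho_d$ on the simplex $\{u\in\RR_{\geq0}^\Sigma:\sum u_\sigma=1\}$, with $\rho_\sigma=0$ near the face $u_\sigma=0$. Regard it as a function of $(z,r)$, $z\neq0$, through $u_\sigma=r_\sigma|z_\sigma|^2/\sum_{\sigma'}r_{\sigma'}|z_{\sigma'}|^2$. Put
\[
\cK(z,r):=(d-1)!\;z^{-\one}\,D\rho_2\wedge\dots\wedge D\rho_d ,
\]
and let $\cK^0$ be the part of $\cK$ without $d\bar z$. We need three properties.
\begin{enumerate}
\item The form $\cK$ vanishes where some $u_\sigma$ is small. It is smooth and $D$-closed, its coefficients are homogeneous under real dilations of $z$, and $\cK\,dz$ is $\Gamma$-invariant.
\item For fixed $r$, the form $\cK$ is, up to a fixed sign, the Dolbeault form of the \v Cech cocycle $z^{-\one}$ for the cover $\{z_\sigma\neq0\}$. This is the usual comparison by a partition of unity.
\item If all $z_\sigma\neq0$, then $\int_\cH\cK^0(z,\cdot)=\pm z^{-\one}$ with a fixed sign. Indeed, $r\mapsto u$ is a diffeomorphism onto the open simplex. The self-map $(\rho_\sigma)$ of the simplex preserves all faces, so it has degree one.
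\end{enumerate}
As $w$ is nilpotent, $\ee(\lambda\cdot w)$ is a polynomial in $\lambda$, and we can define
\[
\mathbf E:=\regsum_{\lambda\in\Lambda}\ee_y(\lambda)\,\ee(\lambda\cdot w)\,\cK(z+\lambda,r).
\]
By (1) this is a closed invariant $\mathscr F$-valued form. The difference $\mathbf E-\cK$ is smooth and closed near $z=0$. By (2) and Step 2, the form $\mathbf E$ represents $\pm\Theta$.

\emph{Step 4: evaluation.} Over $x+z$ the frame of Step 2 equals $\ee_y(x)\ee(x\cdot w)\,\sfs_{x,y}\,dz$. So the expansion $\mathbf E_{x,y}$ is given by the same sum as $\mathbf E$, taken over $\lambda\in x+\Lambda$. Applying $\partial_z^{\alpha-\one}\partial_w^\beta$ at $(0,0)$ and dropping the terms with $d\bar z$ is a map to the de Rham complex of $\cH$ which extends $\ell_\Phi$. Hence $\ell_\Phi(\vartheta)=\pm(2\pi\ii)^{|\beta|}I(0)$, where
\[
I(s):=\int_{\cH/\Gamma}\ \regsum_{\lambda\in x+\Lambda}\ee_y(\lambda)\,\lambda^\beta N(\lambda)^{-s}\,\bigl(\partial_z^{\alpha-\one}\cK^0\bigr)(\lambda,r).
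\]
By (1), the factor after $\ee_y(\lambda)$ is a smooth homogeneous function of $\lambda\in\CC^\Sigma\setminus0$. So $I(s)$ is entire. For large $\operatorname{Re}s$ the sum converges absolutely, and we can unfold the integral. By (3) this gives $I(s)=\pm(-1)^{|\alpha-\one|}(\alpha-\one)!\,\zeta(\Phi,s)$.
\end{proof}

\part{$p$-adic $L$-functions on families of Hecke characters}

We turn the expansions of the first part into a series for the critical values. Both the existence and the non-existence results are read off from this series.

\section{Families of Hecke characters}

We view an algebraic Hecke character of infinity type $\mu\in\ZZ^J$ as a locally constant character $\chi=\prod_v\chi_v$ of the finite ideles with $\chi(\lambda)=\lambda^\mu$ for $\lambda\in L^\times$. The infinity types are the $\mu$ induced from $K$ for which $\mu(\sigma)+\mu(\bar\sigma)$ is independent of $\sigma$. Let $n_v(\chi)$ be the conductor exponent at $v$ and $\varpi_v$ a uniformizer. If $n_v(\chi)=0$ we put $\chi(v):=\chi_v(\varpi_v)$. We write $L_\frf(\chi,s)$ for the $L$-function without the Euler factors at $\frf$. From now on, \emph{critical} means that $\mu=\beta-\alpha$ with $\alpha\in\NN_{>0}^\Sigma$ and $\beta\in\NN^\Sb$.

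Fix an ideal $\frf\subseteq\sO_L$ prime to $p$, and let $X$ be the character variety over $\Cp$ of $G:=\Gal(L(p^\infty\frf)/L)$. We regard its points $\kappa$ as characters of the finite ideles. For each idele $a$, the function $\kappa\mapsto\kappa(a)$ is analytic of absolute value $1$. An algebraic $\chi$ of conductor dividing $p^\infty\frf$ is identified with the point
\[
\widehat\chi(a):=\chi(a)\,a^{-\mu}.
\]
The \emph{weight} $\wt(\kappa)\in\CC_p^J$ is defined by $\log\kappa(u)=-\sum_\sigma\wt(\kappa)(\sigma)\log\sigma(u)$ for $u\in(\sO_L\otimes\ZZ_p)^\times$. The points of weight $\mu\in\ZZ^J$ are exactly the algebraic characters of infinity type $\mu$.

Write $G=G_{\mathrm{tors}}\times G_0$ and choose a $\ZZ_p$-basis $(g_i)$ of $G_0$. The affinoid subgroups
\[
X_k:=\{\kappa:\ |\kappa(g_i)^{p^k}-1|_p\leq p^{-2}\text{ for all }i\}
\]
exhaust $X$. The map $\wt$ is $\kappa\mapsto(\log\kappa(g_i))_i$ followed by a linear injection, whose image contains all infinity types. In particular, it makes $X_k$ a finite \'etale cover of a polydisc.

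\begin{definition}\label{def:family}
An infinity type $\nu$ is \emph{positive} if $\nu\leq0$ on $\Sigma$ and $\nu\geq0$ on $\Sb$. A \emph{family} is a subvariety $\cX=\wt^{-1}(\mu_0+V)$, where $\mu_0$ is a critical infinity type and $V\neq0$ is the $\Cp$-span of positive infinity types $\nu_1,\dots,\nu_l$. A prime $\frp\mid p$ is \emph{moving} if some $\nu_i$ is non-zero on $J_\frp$.
\end{definition}

A family is smooth of dimension $\dim V$. It is a coset of the group $H:=\wt^{-1}(V)$, which is a character variety with an analyticity condition in the sense of \cite{KS26}. By positivity, the slope \eqref{eq:slope} is constant on the critical characters of $\cX$ if and only if every $\beta(\tau)$ and $\alpha(\sigma)$ occurring in it is constant.

\begin{example}\label{ex:families}
For an embedding $\sigma$ of $K$ in the CM type, let $\nu_\sigma$ be the type induced from $\bar\sigma-\sigma$.
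\begin{enumerate}
\item The critical characters with a given $\beta$ lie on one curve $\cX_\beta$, with direction $-\one$. Its slope is constant if all signs are $+$.
\item The directions $-\one$ and all $\nu_\sigma$ give the family $\cX_{\mathrm{all}}$, which contains all critical characters.
\item Let $\eps_\frp=-$ exactly when $\Sigma_\frp=\emptyset$. The slope is constant in the direction $-\one$, and in all directions $\nu_\sigma$ such that $\sigma$ induces a prime of $K$ all of whose embeddings lie in the CM type.
\item Let $\mathfrak P\neq\overline{\mathfrak P}$ be conjugate primes of $K$ above $p$, ordinary or not. Take the sign $+$ above $\mathfrak P$ and $-$ above $\overline{\mathfrak P}$. The slope is constant in all directions $\nu_\sigma$ such that $\sigma$ induces $\mathfrak P$.
\end{enumerate}
\end{example}

For an infinity type $\nu$ which is sufficiently divisible by $p$, let $\xi_\nu$ be the unique algebraic character of type $\nu$ close to $1$ in $X$. Then $\xi_{\nu+\nu'}=\xi_\nu\xi_{\nu'}$. As $\widehat\xi_\nu$ has values in $1+p^2\OCp$, the character $\xi_\nu$ is unramified outside $p$. On $\sO_\frp^\times$ it equals $u^\nu\exp(-\sum\nu(\sigma)\log\sigma(u))$, so it is trivial on $1+\frp\sO_\frp$.

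\begin{lemma}\label{lem:families}
Let $\cX$ be a family and $H^\circ$ the identity component of $H$.
\begin{enumerate}
\item There is a $k_0$ such that the weights on $X_k$ have absolute value at most $p^{k+k_0}$, and every algebraic $\chi\in X_k$ is trivial on $1+p^{k+k_0}\sO_\frp$ for all $\frp\mid p$.
\item For large $k$, every connected component of $\cX\cap X_k$ contains a character of type $\mu_0$. If $\chi\in\cX$ is critical, the critical characters $\chi\xi_\nu$ with $\nu\in\sum\NN\nu_i$ are Zariski dense in every small polydisc around $\chi$ in $\cX$.
\item $H^\circ$ is an open polydisc. It contains a sequence of characters of finite order whose conductor exponents tend to infinity at all moving primes, and are $0$ at the other primes above $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $\kappa\in X_k$ and $M=p^k\#G_{\mathrm{tors}}$, the character $\kappa^M$ has values in $1+p^2\OCp$. This bounds the weight. It also shows that $\kappa(u)=\exp\log\kappa(u)$ when $u$ is an $M$-th power, which bounds the conductor.

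(2) The space $\cX\cap X_k$ is finite \'etale over a polydisc containing $\mu_0$, so each component maps onto this polydisc. An analytic function near $0\in V$ which vanishes on $p^n\sum\NN\nu_i$ is zero.

(3) By Scholze--Weinstein \cite[\S5.2]{SW}, in the form of \cite[Theorem C]{KS26}, the characters of $G_0$ with derivative in a given subspace form the generic fibre of a $p$-divisible group over $\OCp$. So $H^\circ$ is the generic fibre of a $p$-divisible formal group. For $u\in\sO_\frp^\times$, the bounded function $\kappa\mapsto\kappa(u)$ is a homomorphism from this formal group to $\widehat{\mathbb G}_m$. If $\frp$ is not moving, it has derivative zero and is trivial. If $\frp$ is moving, it is non-trivial for some $u$, and then it is non-zero on the Tate module. An element of the Tate module outside these finitely many kernels gives the sequence.
\end{proof}

\section{The main results}

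For $m\geq1$ let $\mathcal T_v(m)$ be a set of representatives of $\varpi_v^{-m}\sO_v^\times$ modulo $\sO_v$.

\begin{definition}
If $n_v(\chi)=0$, put
\[
E_v^-(\chi):=1-\chi(v),\qquad E_v^+(\chi):=1-\frac{\chi(v)^{-1}}{Nv}.
\]
If $n:=n_v(\chi)\geq1$, put
\[
E_v^-(\chi):=1,\qquad E_v^+(\chi):=Nv^{-n}\sum_{t\in\mathcal T_v(n)}\chi_v(t)\psi_v(t).
\]
For critical $\chi$ and a choice of signs $\eps$, put
\[
\cL^\eps(\chi):=\Omega_p^{\alpha+\beta}\prod_{\frp\mid p}E_\frp^{\eps_\frp}(\chi)\cdot\frac{(\alpha-\one)!\,(2\pi\ii)^{|\beta|}L_\frf(\chi,0)}{\Omega^{\alpha+\beta}}.
\]
\end{definition}

The last quotient is algebraic by \cite{KS25}, so only the embedding $\overline\QQ\subset\Cp$ matters. Up to the choice of $\psi$, the product of the $E^+_\frp$ is the factor at $p$ in \cite{KS26}.

Choose an auxiliary prime $\frc\nmid p\frf$, and if $\frf=\sO_L$ a second prime $\frl\nmid p\frc$. Put
\[
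\Pi(\kappa):=\Bigl(1-\frac{\kappa(\frc)^{-1}}{N\frc}\Bigr)\bigl(1-\kappa(\frl)\bigr).
\]
If $\frf\neq\sO_L$, we omit the second factor and set $\frl:=\sO_L$. We write $N$ also for the norm character.

\begin{theorem}\label{thmA}
Let $\cX$ be a family on which the slope $h_\eps$ has the constant value $h$. There is a unique meromorphic function $L_p$ on $\cX$ with $L_p(\chi)=\cL^\eps(\chi)$ for all critical $\chi\in\cX$. It is rigid analytic if $\dim\cX\geq2$. If $\dim\cX=1$, it is rigid analytic except for at most a simple pole at $N^{-1}$ and, when $\frf=\sO_L$, at the trivial character. Moreover $|\Pi L_p|_p=O(p^{kh})$ on $\cX\cap X_k$.
\end{theorem}

We do not decide whether these poles occur. We write $L_{p,\beta}$ for the function on $\cX_\beta$ with all signs $+$.

\begin{corollary}\label{cor:beta}
Let $\frf\neq\sO_L$ and $b\geq0$, and let all signs be $+$. There is a rigid analytic function on $X$ with value $\cL^\eps(\chi)$ at every critical $\chi$ with $|\beta|\leq b$.
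\end{corollary}
\begin{proof}
The finitely many curves $\cX_\beta$ with $|\beta|\leq b$ are disjoint, closed in $X$, and do not contain $N^{-1}$. As $X$ is quasi-Stein, analytic functions on a closed subvariety extend to $X$ \cite{Ki}.
\end{proof}

For $b=0$ and $p$ unramified, restriction to the $\Sigma$-analytic character variety gives \cite[Theorem A]{KS26}, up to the normalization of $\psi$ and of the periods.

\begin{theorem}\label{thmB}
Let $\cX$ be a family on which $h_\eps$ is not constant, and let $f$ be meromorphic on a connected component $\cX^\circ$. Suppose that, for some positive function $C$ of the infinity type,
\[
|f(\chi)|_p=C(\mu)\,|\cL^\eps(\chi)|_p
\]
for all critical $\chi\in\cX^\circ$ outside a proper closed analytic subset. Then $f=0$.
\end{theorem}

\begin{remark}
If $\mu(\sigma)+\mu(\bar\sigma)\notin\{0,-1,-2\}$, then $\cL^\eps(\chi)\neq0$ by the Euler product and the functional equation. So if $\cX$ contains such a critical type, the zero function does not interpolate either.
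\end{remark}

Let $T$ be a finite set of primes. A $\Cp$-valued function $C_T$ of the components $(\chi_v)_{v\in T}$ is a \emph{local factor} if it is continuous under unramified twists. This means that, wherever it is defined, $C_T((\chi_v\eta_v))\to C_T((\chi_v))$ when the $\eta_v$ are unramified and $\eta_v(\varpi_v)\to1$ in $\Cp$. Every rational expression in Euler factors, Gauss sums and local constants is a local factor.

\begin{theorem}\label{thmC}
Suppose that $\Sigma$ is not ordinary. Let $f$ be meromorphic on a connected component $\cX^\circ$ of $\cX_{\mathrm{all}}$. Each of the following conditions implies $f=0$.
\begin{enumerate}
\item There are a function $C_\infty$ of the infinity type and a local factor $C_T$ such that
\[
f(\chi)=C_\infty(\mu)\,C_T(\chi)\,L_\frf(\chi,0)
\]
for all critical $\chi\in\cX^\circ$ outside a proper closed analytic subset.
\item The function $f$ is analytic, and for every $\beta\neq0$ its restriction to $\cX_\beta\cap\cX^\circ$ is divisible by $L_{p,\beta}$.
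\end{enumerate}
\end{theorem}

\section{A series for the critical values}

Let $S$ be the set of primes dividing $p\frf\frl\frc$, and put $L_S:=\prod_{v\in S}L_v$ and $\sO_S:=\prod_{v\in S}\sO_v$. For $x,t\in L_v$ let $\phi_{x,t}$ be the function on $L_v$ which equals $\psi_v(ta)$ for $a\in x+\sO_v$ and vanishes elsewhere. For $x,t\in L_S$ we take the product over $v\in S$. We call $(x,t)\in L_S^2$ \emph{admissible} if each of $x$ and $t$ is non-integral at some prime not above $p$. For a Schwartz function $\Phi_v$ on $L_v$ put
\[
Z_v(\Phi_v):=\Bigl(L_v(\chi,s)^{-1}\sum_{k\in\ZZ}\Phi_v(\varpi_v^k)\chi_v(\varpi_v)^kNv^{-ks}\Bigr)\Big|_{s=0}.
\]
The expression in brackets is a Laurent polynomial in $Nv^{-s}$. Let $\frb$ run through representatives of the class group which are prime to $S$.

\begin{proposition}\label{prop:series}
There are $C_0,\varrho>0$ and, for admissible $(x,t)$, numbers $B_{ij}(\frb,x,t)$ with
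\[
|B_{ij}(\frb,x,t)|_p\leq C_0\,\varrho^{-|i|-|j|}
\]
such that the following holds. Let $\chi\in X$ be critical. Let $\Phi=\prod_{v\in S}\Phi_v=\sum a_{x,t}\phi_{x,t}$ be a finite sum over admissible pairs, with $\Phi(ua)=\chi(u)^{-1}\Phi(a)$ for $u\in\sO_S^\times$. Then
\begin{multline}\label{eq:series}
\Bigl(\frac{\Omega_p}{\Omega}\Bigr)^{\alpha+\beta}(\alpha-\one)!\,(2\pi\ii)^{|\beta|}L(\chi,0)\prod_{v\in S}Z_v(\Phi_v)\\
=\sum_\frb\chi(\frb)\sum_{x,t}a_{x,t}\sum_{i\leq\alpha-\one,\ j\leq\beta}(\alpha-\one)_i\,(\beta)_j\,t^{\alpha-\one-i}x^{\beta-j}B_{ij}(\frb,x,t).
\end{multline}
\end{proposition}
\begin{proof}
Put $\Lambda:=\frb^{-1}$. For a function $\phi$ on $L_S$ and $\lambda\in L$, let $\phi^\frb(\lambda):=\phi(\lambda)$ if $\lambda\in\Lambda_v$ for all $v\notin S$, and $0$ otherwise. Then $\Phi^\frb(\gamma\lambda)=\gamma^{\alpha-\beta}\Phi^\frb(\lambda)$ for all units $\gamma$. Expanding the Euler product and sorting the ideals by their classes gives
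\[
L(\chi,0)\prod_{v\in S}Z_v(\Phi_v)=\frac1{[\sO_L^\times:\Gamma]}\sum_\frb\chi(\frb)\,\zeta(\Phi^\frb,0).
\]

Given $(x,t)$, choose $x',y\in L$ with $x'-x\in\sO_S$ and $\delta y-t\in\sO_S$, and with $x'\in\Lambda_v$ and $y\in\Lambda_v^*$ for $v\notin S$. The pair $(x',y)$ is admissible, and $\phi_{x,t}^\frb=\omega\,\varphi_{x',y}$ for a root of unity $\omega$. For small $\varrho$, the ring $\mathcal R_\varrho$ contains $\exp(a\cdot Z+b\cdot W)$ for all $a,b\in\sO_S$. By Proposition \ref{prop:expansion} we can therefore write
\[
\pm\frac{(\Omega_p/\Omega)^{\one}}{[\sO_L^\times:\Gamma]}\;\omega\,\vartheta_{x',y}=\exp(t\cdot Z+x\cdot W)\sum_{i,j}B_{ij}(\frb,x,t)Z^iW^j,
\]
with the sign of Theorem \ref{thm:zeta} and with the required bound. The constant $C_0$ absorbs the constant on the left and the ratio of $dz$ to an integral generator.

We have $\partial_{Z_\sigma}=-(\Omega_p/\Omega)(\sigma)\,\partial_{z_\sigma}$ and $\partial_{W_\tau}=(\Omega_p/\Omega)(\tau)\,\partial_{w_\tau}$. Apply $\partial_Z^{\alpha-\one}\partial_W^\beta$ at the origin, and use Theorem \ref{thm:zeta} and the Leibniz rule.
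\end{proof}

We use three kinds of test functions.

\begin{lemma}\label{lem:test}
Let $n:=n_v(\chi)$. The following functions satisfy $\Phi_v(ua)=\chi_v(u)^{-1}\Phi_v(a)$ for $u\in\sO_v^\times$.
\begin{enumerate}
\item For $m\geq\max(n,1)$, the functions
\[
\Phi_v^-:=\sum_{x\in\mathcal T_v(m)}\chi_v(x)^{-1}\phi_{x,0},\qquad \Phi_v^+:=Nv^{-m}\sum_{t\in\mathcal T_v(m)}\chi_v(t)\,\phi_{0,t}.
\]
One has $Z_v(\Phi_v^\pm)=E_v^\pm(\chi)$.
\item For $n\geq2$ and $m:=\lceil n/2\rceil$, choose $c\in\varpi_v^{-n}\sO_v^\times$ with $\chi_v(1+u)=\psi_v(-cu)$ for $u\in\varpi_v^m\sO_v$, and put
\[
\Phi_v^0:=\psi_v(-c)\sum_{x\in\mathcal T_v(m)}\chi_v(x)^{-1}\phi_{x,c/x}.
\]
One has $Z_v(\Phi_v^0)=1$. Moreover $E_v^+(\chi\xi)=\xi_v(c)E_v^+(\chi)$ if $n_v(\xi)\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The function $\Phi_v^-$ is $\chi_v^{-1}$ on $\varpi_v^{-m}\sO_v^\times$ and zero elsewhere. So $Z_v(\Phi_v^-)=L_v(\chi,0)^{-1}$. If $n=0$, then
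\[
\Phi_v^+=\chi(v)^{-m}\bigl(\mathbf 1_{\varpi_v^m\sO_v}-Nv^{-1}\mathbf 1_{\varpi_v^{m-1}\sO_v}\bigr).
\]
If $n\geq1$, the Gauss sum $\Phi_v^+(a)$ vanishes unless $a$ has valuation $m-n$, and then it equals $\chi_v(a)^{-1}E_v^+(\chi)$. In both cases the claim follows.

(2) The element $c$ exists because $u\mapsto\chi_v(1+u)$ is additive on $\varpi_v^m\sO_v$. For $a\in x+\sO_v$ we have $\chi_v(a)^{-1}=\chi_v(x)^{-1}\psi_v(ca/x-c)$. So $\Phi_v^0$ is again $\chi_v^{-1}$ on $\varpi_v^{-m}\sO_v^\times$ and zero elsewhere.

In the sum defining $E_v^+$, for $\chi$ or for $\chi\xi$, replace $t$ by $t(1+u)$ with $u\in\varpi_v^m\sO_v$. This multiplies the summand by $\psi_v((t-c)u)$. Hence only the $t\in c+\varpi_v^{-m}\sO_v$ contribute. For these $\xi_v(t)=\xi_v(c)$, since $m<n$.
\end{proof}

We always take $\Phi_v^-$ for $v\mid\frf\frl$ and $\Phi_v^+$ for $v=\frc$, with $m$ the exponent of $v$ in $\frf\frl\frc$. Then all pairs $(x,t)$ are admissible. These primes turn $L(\chi,0)$ in \eqref{eq:series} into $\Pi(\chi)L_\frf(\chi,0)$.

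Put $\kappa:=\widehat\chi$. Each term on the right of \eqref{eq:series} is $\kappa(\frb)B_{ij}(\frb,x,t)$ times a product of factors indexed by $v\in S$. For $v\nmid p$ the factor is $\kappa_v(x)^{-1}$ or $N\frc^{-1}\kappa_v(t)$. For $\frp\mid p$ we use $\chi_\frp(a)=\kappa_\frp(a)a^{\beta-\alpha}$. With all multi-indices restricted to $J_\frp$, the factor is
\begin{align}
&N\frp^{-m}\kappa_\frp(t)\,\beta!\,t^{\beta-\one}\cdot(\alpha-\one)_i\,t^{-i}&&\text{for }\Phi_\frp^+,\label{eq:plus}\\
&\kappa_\frp(x)^{-1}(\alpha-\one)!\,x^{\alpha}\cdot(\beta)_j\,x^{-j}&&\text{for }\Phi_\frp^-,\label{eq:minus}\\
&c^\alpha\,\psi_\frp(-c)\,\kappa_\frp(x)^{-1}t^{-\one}\cdot(\alpha-\one)_i\,(\beta)_j\,t^{-i}x^{-j}&&\text{for }\Phi_\frp^0.\label{eq:zero}
\end{align}
In \eqref{eq:plus} we have $x_\frp=0$, so only $j=\beta$ occurs on $\Sb_\frp$. In \eqref{eq:minus} we have $t_\frp=0$, so only $i=\alpha-\one$ occurs on $\Sigma_\frp$. The remaining entries of $i$ and $j$ may run over all of $\NN$, because the additional terms vanish.

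\section{Proof of Theorem \ref{thmA}}

For $\kappa\in X$ write $\wt(\kappa)=\beta-\alpha$, so that $\alpha$ and $\beta$ become analytic functions on $X$.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $k_0\geq0$ be as in Lemma \ref{lem:families}(1), and choose $k_1>k_0$ with $p^{k_0-k_1}<\varrho$. For given $k$, use at each $\frp\mid p$ the function $\Phi_\frp^{\eps_\frp}$, with $\varpi_\frp^m\sO_\frp=p^{k+k_1}\sO_\frp$. This $m$ is allowed for all critical $\chi\in X_k$.

Since the slope is constant, the entries of $\beta$ in \eqref{eq:plus} and those of $\alpha$ in \eqref{eq:minus} are constant on $\cX$. So both expressions are analytic functions of $\kappa\in\cX\cap X_k$. There we have
\[
|(\alpha-\one)_i\,t^{-i}|_p\leq p^{(k_0-k_1)|i|},\qquad |(\beta)_j\,x^{-j}|_p\leq p^{(k_0-k_1)|j|}.
\]
As $|N\frp^{-m}|_p=p^{(k+k_1)\#J_\frp}$, the product of the other factors has absolute value at most $p^{(k+k_1)h}$. Hence the series converges uniformly on $\cX\cap X_k$. Its sum $F_k$ is analytic, has size $O(p^{kh})$, and satisfies $F_k(\chi)=\Pi(\chi)\cL^\eps(\chi)$ for all critical $\chi\in\cX\cap X_k$.

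By Lemma \ref{lem:families}(2), the critical characters are Zariski dense in $\cX\cap X_k$ for large $k$. So the $F_k$ glue to an analytic function $F$ on $\cX$. The same density gives uniqueness, and it shows that $\Pi'F=\Pi F'$ for a second choice of auxiliary primes.

By Chebotarev's theorem, the only common zeros of all the $\Pi$ are $N^{-1}$ and, if $\frf=\sO_L$, the trivial character. Neither is critical. Thus the quotients $F/\Pi$ define a meromorphic function $L_p$ with the required values, analytic away from these points. If $\dim\cX\geq2$, it is analytic there too, because $\cX$ is smooth. If $\dim\cX=1$, choose the auxiliary primes so that $\kappa(\frc)$ and $\kappa(\frl)$ have non-zero derivative along $\cX$. Then $\Pi$ has at most simple zeros at the two points.
\end{proof}

\section{Proof of Theorems \ref{thmB} and \ref{thmC}}

Near a sufficiently ramified character the series converges in every direction, but the period depends on the conductor. For imaginary quadratic fields, compare the periods $\Omega_{p,n}$ of \cite{AI}.

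\begin{proposition}\label{prop:local}
Let $\cX$ be any family, $P$ its set of moving primes, and $\eps$ any choice of signs. There is an $n_0\geq2$ with the following property. Let $\chi_1\in\cX$ be critical with $n_\frp(\chi_1)\geq n_0$ for all $\frp\in P$. Then there are $c_\frp\in L_\frp^\times$ of valuation $-n_\frp(\chi_1)$ and an analytic function $F$ on a neighbourhood of $\chi_1$ in $\cX$ such that
\begin{equation}\label{eq:local}
\Pi(\chi)\cL^\eps(\chi)=F(\chi)\prod_{\frp\in P,\ \eps_\frp=+}c_\frp^{\beta}\prod_{\frp\in P,\ \eps_\frp=-}c_\frp^{\alpha}
\end{equation}
for all critical $\chi$ in this neighbourhood.
\end{proposition}
\begin{proof}
Choose $n_0\geq2$ with $|\varpi_\frp|_p^{\lfloor n_0/2\rfloor}<\varrho$ for all $\frp\mid p$. On a small neighbourhood of $\chi_1$ the weights have absolute value at most $1$, and every critical character is of the form $\chi_1\xi_\nu$. As $n_\frp(\xi_\nu)\leq1$, one element $c_\frp$ as in Lemma \ref{lem:test}(2) serves for all of them.

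Use $\Phi_\frp^0$ for $\frp\in P$. In \eqref{eq:zero} we then have $|x|_p,|t|_p>\varrho^{-1}$. For $\frp\notin P$ all weights in $J_\frp$ are constant, and we use $\Phi_\frp^{\eps_\frp}$ with $m$ large. After division by $\prod_{\frp\in P}c_\frp^\alpha$, the right side of \eqref{eq:series} is a uniformly convergent series of analytic functions. This proves \eqref{eq:local} if $\eps_\frp=-$ for all $\frp\in P$, since $E_\frp^-(\chi)=1$ there.

By Lemma \ref{lem:test}(2), $E_\frp^+(\chi)$ is a non-zero constant times $\chi_\frp(c_\frp)=\widehat\chi_\frp(c_\frp)\,c_\frp^{\beta-\alpha}$. This gives the formula for the other signs.
\end{proof}

In the following proofs we assume $f\neq0$, and we choose the auxiliary primes so that $\Pi\neq0$ on $\cX^\circ$. By Lemma \ref{lem:families}(2) and (3), there are critical $\chi_1,\chi_2\in\cX^\circ$ of the same infinity type with
\begin{equation}\label{eq:pair}
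n_0\leq n_\frp(\chi_1)<n_\frp(\chi_2)\qquad\text{for all moving }\frp.
\end{equation}
Multiplying both by the same $\xi_\nu$ preserves \eqref{eq:pair}. By Lemma \ref{lem:families}(2) we may thus assume that both lie outside the exceptional subset, and that $f$ and $\Pi$ are analytic and non-zero at both. For $a=1,2$ let $F_a$ and $c_{a,\frp}$ be attached to $\chi_a$ by Proposition \ref{prop:local}. Put $b_\frp:=c_{2,\frp}/c_{1,\frp}$, so that $|b_\frp|_p>1$.

\begin{proof}[Proof of Theorem \ref{thmB}]
Since $f(\chi_a)\neq0$, we have $F_a(\chi_a)\neq0$. Let $\nu:=\nu_1+\dots+\nu_l$ and $\xi_k:=\xi_{p^k\nu}$. The characters $\chi_a\xi_k$ are critical, tend to $\chi_a$, and have a common infinity type $\beta_k-\alpha_k$. So $C$ cancels from the quotient, and for large $k$
\[
\left|\frac{(\Pi f)(\chi_2\xi_k)}{(\Pi f)(\chi_1\xi_k)}\right|_p=\left|\frac{F_2(\chi_2\xi_k)}{F_1(\chi_1\xi_k)}\right|_p\ \prod_{\frp\in P,\ \eps_\frp=+}|b_\frp^{\beta_k}|_p\prod_{\frp\in P,\ \eps_\frp=-}|b_\frp^{\alpha_k}|_p .
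\]
Both quotients have a finite non-zero limit. All exponents in the two products are non-negative. As the slope is not constant, one of them tends to infinity. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
All primes above $p$ are moving for $\cX_{\mathrm{all}}$.

(1) As $\Sigma$ is not ordinary, some prime of $K$ is induced both by an embedding $\sigma$ in the CM type and by an embedding $\tau$ outside it. Then $\bar\sigma$ and $\bar\tau$ both induce the conjugate prime. Let $\nu$ be induced from
\[
(\tau-\sigma)+(\bar\sigma-\bar\tau).
\]
This is a positive infinity type which is non-zero on $\Sigma$, and its sum over each $J_\frp$ is zero. Hence $|a^\nu|_p=1$ for all ideles $a$, and every algebraic character whose type is a multiple of $\nu$ has values in $\OCp^\times$. So we can choose a positive multiple $\nu'$ of $\nu$ such that $\xi:=\xi_{\nu'}$ is unramified everywhere and $|\xi(v)-1|_p<1$ for all $v\in T$.

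Put $\xi_k:=\xi^{p^k}$. Then $\xi_k\to1$ in $X$, and $\xi_k(v)\to1$ for $v\in T$. So $f(\chi_a\xi_k)$ and $C_T(\chi_a\xi_k)$ tend to their values at $\chi_a$, which are non-zero. As $C_\infty$ cancels, the quotient
\[
L_\frf(\chi_2\xi_k,0)/L_\frf(\chi_1\xi_k,0)
\]
converges in $\Cp$. Now apply Proposition \ref{prop:local} with all signs $-$. We have $F_a(\chi_a)\neq0$, because $L_\frf(\chi_a,0)\neq0$. So for large $k$ the quotient has absolute value a positive constant times $\prod_\frp|b_\frp^{\alpha_k}|_p$, where $\beta_k-\alpha_k$ is the type of $\chi_a\xi_k$. This tends to infinity, a contradiction.

(2) We take all signs $+$ and choose the pair $\chi_1,\chi_2$ differently. Let $\mathbb D$ be the identity component of $\wt^{-1}(\Cp\one)$. It is an open disc by Lemma \ref{lem:families}(3). Choose $\chi_1\in\cX^\circ$ of type $-3\cdot\one$ with $n_\frp(\chi_1)\geq n_0$ for all $\frp\mid p$. Then choose $\eta\in\mathbb D$ of finite order such that $\chi_2:=\chi_1\eta$ has a larger conductor exponent at the $\frp$ with $\Sigma_\frp\neq\emptyset$, and the same one at the others. Thus $|b_\frp|_p\geq1$, with strict inequality if $\Sigma_\frp\neq\emptyset$.

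Multiply both characters by a suitable $\xi_\nu$, with $\nu$ a non-negative combination of $-\one$ and the $\nu_\sigma$. We may then assume that $f$ and $\Pi$ do not vanish at $\chi_1$ and $\chi_2$. We still have $\mu(\sigma)+\mu(\bar\sigma)\leq-3$, so the Euler product for $L_\frf(\chi_2,0)$ converges absolutely. Hence $F_2(\chi_2)\neq0$.

Let $\xi_k:=\xi_{p^k\nu''}$ with $\nu'':=\sum_{\tau\in\Sb}\tau$. The disc $\chi_1\xi_k\mathbb D$ lies in a curve $\cX_{\beta_k}$, where $\beta_k\geq p^k\nu''$. Consider the analytic function
\[
g_k(\kappa):=L_{p,\beta_k}(\chi_1\xi_k\kappa)
\]
on $\mathbb D$. Let $D_0\subset D_1$ be closed discs around $1$ of radii $r_0<r_1$, with $D_0$ small and $\eta\in D_1$. By Zariski density, \eqref{eq:local} holds for $L_{p,\beta_k}$ on all of $\chi_1\xi_kD_0$. So there is a constant $C_1$ such that, for large $k$,
\[
\|g_k\|_{D_0}\leq C_1\prod_\frp|c_{1,\frp}^{\beta_k}|_p,\qquad \|g_k\|_{D_1}\geq|g_k(\eta)|_p\geq C_1^{-1}\prod_\frp|c_{2,\frp}^{\beta_k}|_p .
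\]
Let $m_k$ be the number of zeros of $g_k$ in $D_1$, with multiplicity. The Newton polygon gives $\|g_k\|_{D_1}\leq(r_1/r_0)^{m_k}\|g_k\|_{D_0}$. Therefore
\[
(r_1/r_0)^{m_k}\geq C_1^{-2}\prod_\frp|b_\frp^{\beta_k}|_p .
\]
For some $\frp$ both $\Sigma_\frp$ and $\Sb_\frp$ are non-empty. So $m_k$ grows at least like a positive multiple of $p^k$.

On the other hand, $f(\chi_1\xi_k\kappa)$ converges uniformly on $D_1$ to the non-zero function $f(\chi_1\kappa)$. Its number of zeros in $D_1$ is therefore eventually constant. For large $k$ it cannot be divisible by $g_k$.
\end{proof}

\end{document}
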